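\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\reg}{{\rm reg}}
\newcommand{\Imm}{{\rm Im}\,}
\newcommand{\Spec}{{\rm Spec}\,}
\newcommand{\St}[1]{\par\medskip{\bf #1.}\ }
\newcommand{\Proof}{\par\smallskip{\bf Proof}.\ \ }
\renewcommand{\thesection}{\S\arabic{section}.}

\title{Painlev\'e systems and monodromy varieties\\ without linear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Why does a Painlev\'e equation have monodromy data? The usual answer is that a Lax pair has been found for it. We show that monodromy data can be constructed from the space of initial conditions itself, in every dimension and with no linear equation.

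Saito and Umemura \cite{SU} explained the Hamiltonian and the B\"acklund transformations of $P_{II}$ by the geometry of Okamoto's surface. This surface has only constant regular functions. Yet the Riemann--Hilbert correspondence identifies it analytically, for general parameters, with an affine surface. Constructions of such correspondences start from linear differential equations (cf.\ \cite{Si}, \cite{IIS}, \cite{PS}). Kontsevich and Soibelman \cite{KS} have argued from mirror symmetry that an affine variety should be attached to an abstract complex integrable system as well.

Our starting point is the limit studied by Boutroux \cite{Bo}, in which a Painlev\'e equation becomes integrable by elliptic functions. Let $X$ be a variety of dimension $2g$ with a volume form. Suppose that a scaling degenerates $X$ to a variety fibred over a cone by abelian varieties of dimension $g$, and that the Kodaira--Spencer map of this degeneration is nondegenerate. The precise conditions are in Definition (1.1). The scaling defines the ring $A$ of holomorphic functions of exponential type on $X$. The main result, Theorem (5.4), says:
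\begin{quote}\it
There is a nonzero $h\in A$ such that $A[1/h]$ is finitely generated and the map $X\setminus\{h=0\}\to\Spec A[1/h]$ is biholomorphic.
\end{quote}
The variety $X$ may be singular, the singular fibres of the limit are arbitrary, and neither a symplectic form nor a real structure is needed. In \S6 we prove that $A$ is preserved by flops and by the Painlev\'e flows. Thus $A$ is a ring of first integrals which separates the general solutions, and on which B\"acklund transformations and nonlinear monodromy act. In \S7 we check the hypotheses for $P_{II}$ and for the Calogero--Moser spaces of arbitrary finite groups acting on abelian varieties. For the latter we know of no linear problem in general.

The theorem is a birational statement. We do not prove that $A$ itself is finitely generated, and where a linear problem is available it gives finer information. Nor do we treat systems whose scaling limit has no abelian fibre.

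The estimates of \S3 are analogues of Ueda's bound \cite{U} for plurisubharmonic functions near a curve of finite type. For a recent study of the boundary of the space of $P_{VI}$ see \cite{ELO}. The coordinates $y$ of \S2 are the familiar affine coordinates on the base of an integrable system \cite[\S4]{KS}. The passage from functions of slow growth to an affine variety in \S5 follows the plan of Siegel, Mok \cite{Mo} and Demailly \cite{De}. Unlike Mok and Demailly, we have neither a metric of positive curvature nor a plurisubharmonic exhaustion. The main work is to produce any nonconstant holomorphic function at all. We do so by means of algebraic sections of one line bundle with poles of very high order.

All varieties are defined over $\C$. We write psh for plurisubharmonic. The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Boutroux degenerations.}

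Let $g\ge1$ and $n=2g$. An affine cone is the spectrum of a graded domain generated by finitely many elements of positive degree. Its vertex is denoted by $0$.

\St{Definition (1.1)} A {\it Boutroux degeneration} of $X$ is a normal quasi-projective variety $\X$ of dimension $n+1$, with a $\C^*$-action and a regular function $\lambda$ of weight $d>0$, such that $X=\lambda^{-1}(1)$ and the following conditions hold.
\begin{itemize}
\item[(a)] The limit $\lim_{\sigma\to0}\sigma x$ exists for every $x\in\X$.
\item[(b)] The fibre $M=\lambda^{-1}(0)$ is reduced and irreducible. There is a proper equivariant morphism $\pi$ from $M$ onto an affine cone $B$, whose general fibre $F_b$ is an abelian variety of dimension $g$.
\item[(c)] Let $\delta$ be the connecting homomorphism of
$$0\to\OO_M\stackrel{\lambda}{\to}\OO_\X/\lambda^2\to\OO_M\to0 .$$
The derivation $\delta:\OO_B\to R^1\pi_*\OO_M$ induces an isomorphism $\Omega^1_B\to R^1\pi_*\OO_M$ at the general point of $B$.
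\item[(d)] There is an algebraic $n$-form $\Omega$ without zeros or poles on $X_\reg$.
\end{itemize}

Condition (c) says that the obstructions to lifting the first integrals of the limit to first order in $\lambda$ are independent.

Put $X_\lambda$ for the fibres of $\lambda$. For $r>0$ we write $r\cdot x$ for the action of $r^{1/d}$. Degrees of homogeneity refer to this action, so $\lambda$ has degree $1$. Let $B^\circ\subset B\setminus0$ be a dense invariant open set over which $B$ and $\pi$ are smooth, the fibres are abelian varieties, and the map in (c) is bijective. Let $\X^\circ$ be the smooth locus of the morphism $\lambda$, with $M\setminus\pi^{-1}(B^\circ)$ removed.

We use a theorem of Simpson \cite[Theorem 11.2]{Si}. Let $\C^*$ act on a variety with an ample linearized line bundle, let the fixed locus be proper, and assume (a). Then the points without a limit as $\sigma\to\infty$ form an open set with a separated proper geometric quotient. The same holds over a base with trivial action. On a normal quasi-projective variety, the linearization and a covering by invariant affine open sets exist by Sumihiro's theorem.

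In our case the open set is $\X\setminus\pi^{-1}(0)$. Locally on its compact quotient there are invertible functions of positive weight. A partition of unity therefore gives a continuous function $\rho>0$ on this open set with $\rho(\sigma x)=|\sigma|^d\rho(x)$, and the sets $\{1/C\le\rho\le C\}$ are compact. Two such functions have a bounded ratio. We choose $\rho$ so that $\rho|_M$ is pulled back from $B$. On $X$, the function $\rho$ is an exhaustion with a positive lower bound. We set
$$
A_k=\Big\{f\ \mbox{holomorphic on}\ X\ \Big|\ \limsup_{\rho\to\infty}\frac{\log|f|}{\rho}\le k\Big\},\qquad A=\bigcup_{k\ge0}A_k .
$$

\St{Lemma (1.2)} {\it $X$ is the complement of a nef effective Cartier divisor $D$ in an irreducible normal projective variety $\bar X$. If $L$ is a high power of an ample line bundle on $\bar X$ and $V_m=H^0(\bar X,L(mD))$, then $\dim V_m\ge cm^g$ for large $m$.}

\Proof Let $\X'=\{(x,\mu)\mid\mu^d=\lambda(x)\}$, with $\mu$ of weight $1$. It is finite and flat over $\X$, and regular in codimension one because $M$ is reduced. So it is normal. It is connected by (a). Let $\bar X$ be the quotient of $\X'\setminus\pi^{-1}(0)$. For sufficiently divisible $l$, the equation $\mu^l=0$ defines a Cartier divisor $D$ with complement $X$. On $D_{\rm red}$, the bundle $\OO(D)$ is the pull-back of an ample bundle on ${\rm Proj}\,B$. Hence $D$ is nef.

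A power of an ample linearized bundle on $\X'$ descends to a bundle $L_0$ on $\bar X$. It is very ample on $X$ and relatively ample for $D_{\rm red}\to{\rm Proj}\,B$. For large $m$, the bundle $L_0(mD)$ is ample on $D$ and its sections embed $X$. By the Nakai criterion it is ample.

Since $\dim{\rm Proj}\,B=g-1$, we have $L^gD^g>0$ for ample $L$. After replacing $L$ by a high power, the polynomial $\chi(L(mD))$ has a nonzero coefficient of $m^g$. It equals $\dim V_m$ for all $m\ge0$ by Fujita's vanishing theorem \cite[1.4.35]{La}. This proves the lemma.

\medskip
We take $L$ very ample, with a Fubini--Study norm. Let $\theta$ be its curvature, normalized so that $\ddb\log\|s\|\ge-\theta$ for holomorphic sections $s$. We call $\phi$ {\it $\epsilon$-psh} if it becomes psh after adding $\epsilon$ times a local potential of $\theta$. For a function $\phi$ on $X$ we define $\phi_r$ on $X_{1/r}$ by $\phi_r(x)=\phi(r\cdot x)$. The map $x\mapsto r\cdot x$ is a restriction of the quotient map onto $\bar X$. So on compact subsets of $\X\setminus\pi^{-1}(0)$ the pull-backs of $\theta$, and their local potentials, are bounded uniformly in $r$.

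A {\it box} is a small coordinate neighbourhood $\{|\lambda|<\eta,\ |z|<1\}\Subset\X^\circ$ of a point of $M$, where $z_1,\dots,z_n$ are rational functions. On $\X'$ the relative form defined by $\Omega$ has zeros and poles only along $M$. So in a box the pull-back of $\Omega$ to $X_{1/r}$ is $dz_1\wedge\dots\wedge dz_n$ times a function whose modulus is comparable to a fixed power of $r$.

The next lemma lets us avoid the singular fibres.

\St{Lemma (1.3)} {\it Let $Z\subset\X$ be Zariski closed and contain no fibre of $\lambda$. Let $O$ be a neighbourhood of a compact set $S\subset\X\setminus\pi^{-1}(0)$. There are a compact set $E\subset O\setminus Z$ and a constant $C$ such that, for every $\epsilon$-psh function $\phi$ and $r\ge1$,}
$$\sup_{S\cap X_{1/r}}\phi_r\le\sup_{E\cap X_{1/r}}\phi_r+C\epsilon .$$

\Proof The question is local near a point $x\in S$. Take general linear functions $z=(z',z_n)$ vanishing at $x$ in a local embedding. The map $(\lambda,z)$ is finite near $x$, and $x$ is isolated in $Z\cap\{\lambda=\lambda(x),\,z'=0\}$. For $0<\eta'\ll\eta\ll1$, the compact set where $|z_n|=\eta$ and $|z'|,|\lambda-\lambda(x)|\le\eta'$ misses $Z$. Now apply the maximum principle on the curves where $(\lambda,z')$ is constant and $|z_n|\le\eta$.

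\medskip
Take $S=\{\rho=1\}$ and $Z=\X\setminus\X^\circ$. We find finitely many boxes with the following property. A holomorphic function $f$ on $X$ lies in $A_k$ as soon as $|f_r|\le Ce^{kr}$ on the parts $|z|\le1/2$ of these boxes. Since $X$ is normal, it is enough that $f$ be defined on $X_\reg$.

We shall often use the compactness theorem for psh functions. On a connected manifold, $1$-psh functions which are locally uniformly bounded above, and whose suprema on a fixed compact set are bounded below, form a relatively compact family in $L^1_{\rm loc}$. If $\phi_\nu\to\phi$ in this family and $x_\nu\to x$, then $\limsup\phi_\nu(x_\nu)\le\phi(x)$. Using chains of boxes, we apply this also to functions on varying fibres $X_\lambda$.

\section{Action-angle functions near a smooth fibre.}

Fix $b\in B^\circ$ and a contractible Stein neighbourhood $U\Subset B^\circ$ of the arc $\{s\cdot b\mid1\le s\le4\}$. We shrink $U$ around the arc when necessary. By (c), $\delta$ identifies $H^q(\pi^{-1}U,\OO_M)$ with $\Omega^q(U)$. In particular a class $\ell\in H^1(F_b,\C)=H^1(\pi^{-1}U,\C)$ defines a holomorphic $1$-form on $U$.

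\St{Lemma (2.1)} {\it This form is $da_\ell$ for a unique function $a_\ell$ of degree $1$. There are a tubular neighbourhood $\V\Subset\X^\circ$ of $\pi^{-1}U$ and $C^\infty$ functions $W_\ell$ on its universal covering, linear in $\ell$, with the following properties.

{\bf(i)} $W_\ell=a_\ell\circ\pi$ for $\lambda=0$.

{\bf(ii)} $W_\ell$ increases by $\lambda\,\ell(\gamma)$ along a loop $\gamma$.

{\bf(iii)} Locally, $W_\ell$ is a holomorphic function plus $\lambda^{g+4}$ times a $C^\infty$ function.}

\Proof Put $\OO_j=\OO_\X/\lambda^{j+1}$ and take analytic cohomology on $\pi^{-1}U$. Let $\delta_j$ be the connecting map of $0\to\OO_j\stackrel{\lambda}{\to}\OO_{j+1}\to\OO_0\to0$. It reduces to $\delta$ modulo $\lambda$. The map $\delta$ kills every class that lifts to $\OO_1$. In particular $\delta\delta a=0$ for $a\in\OO(U)$. As $\delta$ satisfies the Leibniz rule, it acts on $\Omega^1(U)$ as the exterior derivative.

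Let $\xi\in H^1(\OO_j)$, $j\ge1$. Its reduction is a closed form, hence equals $\delta a$ for some $a$. So $\xi-\delta_ja=\lambda\xi'$ with $\xi'\in H^1(\OO_{j-1})$, and $\lambda\xi=\lambda^2\xi'$ in $H^1(\OO_{j+1})$. Repeating this, we get $\lambda\xi\in\lambda^{j+1}H^1(\OO_0)$. Thus $\lambda$ annihilates $H^1(\OO_j)$.

The class $\ell$ lifts to every $\OO_j$, so its form is closed. This form has degree $1$ because $\delta$ lowers degrees by $1$. It therefore has a unique primitive of degree $1$. For $j=g+3$, the constant \v Cech cocycle $\lambda\ell$ is the coboundary of a cochain of $\OO_j$. By the definition of $\delta$, with the appropriate convention of sign, the reduction of this cochain is $a_\ell$ plus a constant, which we subtract. Lift the cochain to holomorphic functions and patch them by a partition of unity. This gives $W_\ell$.

\medskip
Let $\ell_1,\dots,\ell_n$ be a basis of $H^1(F_b,\R)$. Write $W=(W_1,\dots,W_n)$ and $a=(a_1,\dots,a_n)$ for the corresponding functions. The differentials below are taken along the fibres of $\lambda$.

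\St{Lemma (2.2)} {\it {\bf(i)} The functions $y=\Imm a$ are real coordinates on $U$.

{\bf(ii)} The forms
$$\Xi=\lambda^{-g}\,\partial W_1\wedge\dots\wedge\partial W_n,\qquad
\eta_j=(-1)^{j-1}\lambda^{1-g}\bigwedge_{k\ne j}\partial W_k$$
extend smoothly to $\lambda=0$. There $\Xi$ has no zero and is homogeneous of degree $g$.}

\Proof The maps $H^1(F_b,\R)\to H^1(F_b,\OO)\to T_b^*B$ are bijective, so $y$ is a local diffeomorphism. Being of degree $1$, it has no zero and is injective on the arc. This gives (i) after shrinking $U$.

For $\lambda=0$ the Jacobian matrix of $W$ has rank $g$, which gives the divisibility in (ii). Over a point $b'\in U$, change the basis by a complex matrix of determinant $1$ so that $\ell_1,\dots,\ell_g$ are holomorphic $1$-forms on $F_{b'}$. For $j\le g$ we have $da_j(b')=0$. Then $\partial W_j/\partial\lambda$ is holomorphic on the covering of $F_{b'}$ and has the periods of $\ell_j$, so its differential is $\ell_j$. Hence along $F_{b'}$
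$$\Xi=\ell_1\wedge\dots\wedge\ell_g\wedge da_{g+1}\wedge\dots\wedge da_n ,$$
and (ii) follows.

\medskip
From now on $\lambda$ is real and small. Then $\Imm W$ is single valued and $dv=\Xi\wedge\bar\Xi$ is a volume form. Let $\chi\ge0$ be a nonzero $C^\infty$ function on $\R^n$ with small support near $y(b)$. For an $\epsilon$-psh function $\phi\not\equiv-\infty$ on $X$ and large $r$, we put
$$I(r)=\int_{\V\cap X_{1/r}}\phi_r\,\chi(\Imm W)\,dv\ \Big/\int_{\V\cap X_{1/r}}\chi(\Imm W)\,dv .$$
We call $I$ a {\it mean}. It is almost a convex function of $r$.

\St{Proposition (2.3)} {\it There are a compact set $S\subset\V$ and a constant $C$, independent of $\phi$ and $\epsilon$, such that for large $r$}
$$I(4r)-3I(2r)+2I(r)\ \ge\ -C\epsilon r^2-\frac Cr\int_{S\cap X_{1/r}}|\phi_r|\,dv .$$

\Proof Put $\lambda=1/r$ and $\chi_s(y)=s^{-n}\chi(y/s)$. Transport the measure defining $I(sr)$ to $X_\lambda$ by the action of $s$. It depends smoothly on $\lambda$. By Lemma (2.2), its value at $\lambda=0$ is $c\chi_s(y)dv$, with $c$ independent of $s$. So, up to the last error term in the statement, the left side is
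$$c\int\phi_r\,(\chi_4-3\chi_2+2\chi_1)(\Imm W)\,dv .$$
Differentiating $\int f(sy)\chi(y)dy$ twice shows that $\partial_s^2\chi_s=\sum\partial_j\partial_k(s^{-2}y_jy_k\chi_s)$. Hence
$$\chi_4-3\chi_2+2\chi_1=\sum_{j,k}\partial_j\partial_k\chi_{jk},\qquad
\chi_{jk}=y_jy_k\int_1^4\min(2s-2,\,4-s)\,\chi_s\,\frac{ds}{s^2}.$$
The matrix $(\chi_{jk})$ is positive semidefinite. So
$$\tau=i\sum\chi_{jk}(\Imm W)\,\eta_j\wedge\bar\eta_k$$
is a positive $(n-1,n-1)$-form on $X_\lambda$ with compact support, bounded uniformly in $\lambda$.

If $W$ were holomorphic, then $w=W/\lambda$ would be local coordinates, with $\Xi=\lambda^gdw_1\wedge\dots\wedge dw_n$ and with $\eta_j$ the contraction of $\Xi$ by $\partial/\partial w_j$. Since $\Imm W=\lambda\,\Imm w$, we would have
$$\ddb\tau=\frac{\lambda^2}4\sum(\partial_j\partial_k\chi_{jk})(\Imm W)\,dv .$$
By Lemma (2.1), (iii), this holds with an error $O(\lambda^3)$. Finally
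$$\int\phi_r\,\ddb\tau=\int\ddb\phi_r\wedge\tau\ge-C\epsilon ,$$
and we divide by $\lambda^2$.

\section{Growth of functions and of sections.}

\St{Lemma (3.1)} {\it There are $\epsilon_0>0$ and finitely many means, whose measures are supported in $\{\rho<1.1\}$, with the following property. Let $r\ge1/\epsilon_0$ and let $\phi$ be $\epsilon_0$-psh. Suppose that $\phi\le\rho/r$ on $\{\rho\le2r\}$, with equality at a point where $\rho=r$. Then $I(r)\ge3/4$ for one of these means.}

\Proof Cover $B^\circ\cap\{\rho<1.05\}$ by countably many open sets, each small enough to carry the functions $\chi$ of \S2. In each take a countable uniformly dense set of such functions. This gives a sequence of means. If the lemma is false, there are counterexamples $\phi^\nu$ for the first $\nu$ means, with $r_\nu\to\infty$ and $\epsilon_\nu\to0$.

By Lemma (1.3) we may assume that $\phi^\nu_{r_\nu}(x_\nu)\ge1-o(1)$, where $x_\nu$ converges to a point of $F_b$ with $b\in B^\circ$ and $\rho(b)<1.05$. Near $F_b$, a subsequence of $\phi^\nu_{r_\nu}$ converges in $L^1_{\rm loc}$ to a psh function on $M$. The limit is constant on the compact fibres. So it comes from a psh function near $b$, whose value at $b$ is at least $1$. Its averages over small balls centred at $b$ are at least $1$ as well. Hence one fixed mean of our sequence exceeds $3/4$ for large $\nu$. This is a contradiction.

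\medskip
Write $\phi^*(r)$ for the supremum of $\phi$ on $X\cap\{\rho\le r\}$.

\St{Proposition (3.2)} {\it There are constants $r_*$ and $C$ with the following property. If $\phi$ is $\epsilon$-psh on $X$, $\phi^*(r_*)\le0$ and $R\ge r_*$, then}
$$\phi\le C\max\big(\epsilon R,\ \phi^*(R)/R\big)\,\rho\qquad\mbox{\it on }\{\rho\le R\}.$$

\Proof Choose $\Lambda\ge2$ such that $\rho<\Lambda$ on the neighbourhoods $\V$ of the means in Lemma (3.1). Let $N$ be the maximum of $\phi/\rho$ on $\{\rho\le R\}$, attained at a point where $\rho=r_0$. We may assume $N>0$, so that $r_0>r_*$. We may also assume $N\ge C_1\epsilon R$, with $C_1$ to be chosen. We must show that $\phi^*(R)\ge cNR$. This is clear if $r_0>R/\Lambda$.

Otherwise apply Lemma (3.1) to $\phi/(Nr_0)$. We get a mean of $\phi$ with $I(r_0)\ge0.75Nr_0$. Since $\phi\le N\rho$, we also have $I(r_0/2)\le0.55Nr_0$. Put $I'(r)=(I(2r)-I(r))/r$. Then $I'(r_0/2)\ge0.4N$.

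We claim that $I'(r)\ge N/4$ for all $r=2^jr_0\le R/\Lambda$, $j\ge-1$. Suppose that this holds up to $r$. Then $I(2r)>0$, so $\phi_r$ is positive somewhere on a fixed compact subset of $\V$. Also $\phi_r\le\Lambda Nr$ on $\V$. The compactness theorem for $\phi_r/(Nr)$ gives $\int_S|\phi_r|dv\le CNr$. By Proposition (2.3),
$$I'(2r)\ge I'(r)-C\epsilon r-CN/r .$$
The sum of all these losses is at most $CN/C_1+CN/r_*$. This is less than $0.15N$ if $C_1$ and $r_*$ are large, and the claim follows.

Consequently $I(r)\ge Nr/4$ for $r=2^jr_0\le R/\Lambda$, $j\ge0$. The largest such $r$ gives $\phi^*(R)\ge NR/(8\Lambda)$.

\medskip
We fix the compact set $K=X\cap\{\rho\le r_*\}$, with $r_*$ so large that $K$ has interior points.

\St{Corollary (3.3)} {\it If $f\in A_k$, then $|f|\le e^{Ck\rho}\max_K|f|$. We have $A_0=\C$ and $\dim A_k\le C(k+1)^n$.}

\Proof Apply Proposition (3.2) with $\epsilon=0$ and let $R\to\infty$. For $k=0$, the function $|f|$ attains its maximum, so $f$ is constant. By Lemma (1.3), the functions $(k+1)^{-1}\log|f|$ with $f\in A_k$ and $\max_K|f|=1$ form a relatively compact family on $X_\reg$. Their Lelong numbers at a fixed smooth point are thus bounded. So an element of $A_k$ is determined by its jet of order $C(k+1)$ at this point.

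\medskip
In particular $X$ has no nonconstant regular function, as in \cite[\S4]{SU}. We turn to sections of $L$.

\St{Lemma (3.4)} {\it Let $m\ge1$, $s\in V_m$ and $\phi=\log\|s\|$. Then $\phi^*(r)\le\phi^*(r/2)+Cm$ for $r\ge C$.}

\Proof Let $q$ be holomorphic on the unit disc and take no value more than $p$ times. For fixed $0<a<1/2$ we have
$$\max_{|\zeta|\le1/2}|q|\le e^{Cp}\max_{|\zeta|\le a}|q| .$$
Indeed, for $R$ between the two maxima, the curve $|q|=R$ separates the disc $|\zeta|\le a$ from a path joining the circle $|\zeta|=1/2$ to the boundary. So its length $l(R)$ is at least $c$. On the other hand, the length-area principle \cite[Theorem 2.1]{Ha} gives $\int l(R)^2dR/R\le2\pi^2p$.

In a box, trivialize $L$ by a section $s_0\in V_0$. The complex lines in the slices $\lambda=1/r$ of the box map injectively into algebraic curves of bounded degree in $\bar X$. On such a line, $s/s_0$ is constant or takes no value more than $Cm$ times. So the supremum of $\phi_r$ on $|z|\le1/2$ exceeds that on $|z|\le a$ by at most $Cm$.

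By Lemma (1.3), $\sup_{\rho=r}\phi$ is controlled by finitely many boxes. Since $\pi^{-1}(B^\circ)$ is connected, each of them is joined by a finite chain of boxes to one contained in $\{\rho<1/2\}$. Hence $\sup_{\rho=r}\phi\le\phi^*(r/2)+Cm$ for all large $r$, which proves the lemma.

\medskip
We now obtain an inequality of Bernstein--Walsh type. Its point is that the exponent is only the square root of the order of the pole.

\St{Proposition (3.5)} {\it For large $k$ and $s\in V_{k^2}$, we have}
$$\|s\|\le e^{Ck\rho}\max_K\|s\|\qquad\mbox{\it on }\{\rho\le k\}.$$

\Proof Let $\max_K\|s\|=1$ and $\phi=\log\|s\|$. For fixed $j$, Lemma (3.4) and Proposition (3.2) with $R=k$ give
$$\phi^*(k)\le\phi^*(2^{-j}k)+Cjk^2\le C2^{-j}\max(k^2,\phi^*(k))+Cjk^2 .$$
Choose $j$ with $C2^{-j}\le1/2$. Then $\phi^*(k)\le Ck^2$, and we apply Proposition (3.2) once more.

\section{Construction of functions of exponential type.}

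Consider sequences $k^{-1}\log\|s_k\|$, where $k\to\infty$, $s_k\in V_{k^2}$ and $\max_K\|s_k\|=1$. By Proposition (3.5) and Lemma (1.3), they have convergent subsequences in $L^1_{\rm loc}(X_\reg)$. The set $\PP$ of their limits is compact. Its elements are psh and satisfy $\phi\le C\rho$, with one constant $C$.

By Lemma (1.2) we have $\dim V_{k^2}\ge ck^n$. This is the order of magnitude of the number of monomials of degree at most $k$ in $n$ variables, and it forces $\PP$ to be large.

Choose an affine open set $X^a\subset X_\reg$ and an \'etale map $z:X^a\to\C^n$. We may assume that it gives a coordinate ball $\{|z|<4\}\Subset X^a$. Let $\mathbb B$ be the ball $|z|<1$ in it.

\St{Lemma (4.1)} {\it For every integer $T\ge1$ there are $\phi_T\in\PP$ and a function $\phi'_T$ on $\mathbb B$ such that $\phi'_T-cT^{1-n}|z|^2$ is psh (possibly $-\infty$) and}
$$\max(\phi_T,-T)=\max(\phi'_T,-T)\qquad\mbox{\it on }\mathbb B .$$

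\Proof Trivialize $L$ on the coordinate ball. A normalized section $s\in V_{k^2}$ is bounded there by $e^{C_0k}$, with $C_0$ an integer. So on $\mathbb B$ it differs from its Taylor polynomial $\tilde s$ of degree $(T+C_0)k$ by at most $e^{-Tk}$.

For $0<\kappa<1/n$, let $p_k$ be monic polynomials in one variable, of degree $\lfloor\kappa k\rfloor$, whose zeros become equidistributed for the area measure of the unit disc. Put $P_k=\prod_jp_k(z_j)$. Then
$$k^{-1}\ddb\log|P_k|\longrightarrow\tfrac{\kappa}{2}\,\ddb|z|^2\qquad\mbox{on }\mathbb B .$$
Divisibility of $\tilde s$ by $P_k$ imposes at most $C\kappa T^{n-1}k^n$ linear conditions on $s$. For $\kappa=cT^{1-n}$ this is less than $\dim V_{k^2}$. So there is a normalized solution $s_k$.

Pass to a subsequence such that $k^{-1}\log\|s_k\|\to\phi_T$ and $k^{-1}\log|\tilde s_k|\to\phi'_T$, almost everywhere and in $L^1_{\rm loc}$, unless the second limit is $-\infty$. Divisibility gives the first assertion. The bound for $s_k-\tilde s_k$ gives the second almost everywhere, hence everywhere.

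\St{Lemma (4.2)} {\it There is a psh function $\Psi$ on $X_\reg$ with $-C\le\Psi\le C\rho$, such that $\ddb\Psi\ge\gamma\,\ddb|z|^2$ on $\mathbb B$, where $\gamma\ge0$ and $1/\gamma\in L^2(\mathbb B)$.}

\Proof Put $\Psi=\sum_TT^{-3}\max(\phi_T,-T)$. Regularizing $\phi'_T$ and the maximum shows that $\ddb\max(\phi'_T,-T)$ dominates $cT^{1-n}\ddb|z|^2$ times the characteristic function of $\{\phi_T>-T\}$. So we can take $\gamma\ge cT^{-n-2}$ on this set, for every $T$. Since $\PP$ is compact, $\int_{\mathbb B}e^{-c\phi}\le C$ for all $\phi\in\PP$ \cite[Theorem 4.4.5]{Ho}. The measure of $\mathbb B\cap\{\phi_T\le-T\}$ is therefore at most $Ce^{-cT}$. This proves the lemma.

\medskip
We use H\"ormander's estimate on the Stein Riemann domain $X^a$, with the Euclidean metric of $z$. Let $\psi$ be psh and locally bounded, with $\ddb\psi\ge\gamma\,\ddb|z|^2$ on $\mathbb B$. Let $\beta$ be a smooth $\bar\partial$-closed $(0,1)$-form with compact support in $\mathbb B$. Then $\bar\partial u=\beta$ has a solution with
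$$\int_{X^a}|u|^2e^{-\psi}\le C\int_{\mathbb B}|\beta|^2\gamma^{-1}e^{-\psi}.$$
For smooth strictly psh weights this is \cite[Lemma 4.4.1]{Ho}. Our case follows by convolution on an exhaustion of $X^a$ by Stein domains, since the inverse of a convolution of $\gamma$ is at most the convolution of $1/\gamma$.

\St{Proposition (4.3)} {\it There are $f_1,\dots,f_n\in A$ with $df_1\wedge\dots\wedge df_n\not\equiv0$.}

\Proof The constants in this proof are independent of $T$, unless indicated. By compactness of $\PP$ there is a point $x$ with $|x|<1/4$ and $\phi_T(x)\ge-C$. Fix a cut-off function $\zeta$, equal to $1$ for $|z|\le1/2$ and supported in $|z|<3/4$. Put $G=\zeta\log|z-x|\le0$ and $\nu=2n+4$. We have $\ddb G\ge-C\ddb|z|^2$. So $j\phi'_T+\nu G$ is psh for some $j=j(T)\ge1$. By Lemma (4.1),
$$\Phi=\max(j\phi_T+\nu G,\ -jT)$$
is psh on $X_\reg$. Indeed, on $\mathbb B$ we may replace $\phi_T$ by $\phi'_T$ in this formula.

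The Ohsawa--Takegoshi theorem \cite{OT}, for extension from a point, gives a holomorphic function $q$ on $\mathbb B$ with
$$q(x)=1,\qquad\int_{\mathbb B}|q|^2e^{-2j\phi_T}\le Ce^{-2j\phi_T(x)}\le e^{Cj}.$$
Thus $|q|\le e^{Cj}$ for $|z|\le3/4$. Put $q_0=q$ and $q_l=(z_l-x_l)q$ for $1\le l\le n$. Solve $\bar\partial u_l=q_l\bar\partial\zeta$ with the weight $\Phi+\Psi$. On the support of $\bar\partial\zeta$ this weight is at least $j\phi_T-C$. By the Cauchy--Schwarz inequality,
$$\int|u_l|^2e^{-\Phi-\Psi}\le e^{Cj}\,\|qe^{-j\phi_T}\|_{L^2}\,\|1/\gamma\|_{L^2}\le e^{Cj}.$$
On the ball with centre $x$ and radius $\eta=e^{-jT/\nu}$, the function $u_l$ is holomorphic and $\Phi+\Psi\le Cj-jT$. The Cauchy estimates give
$$|u_l(x)|^2+|du_l(x)|^2\le\eta^{-2n-2}e^{Cj-jT}=e^{Cj-2jT/\nu}.$$
The $1$-jets of $q_0,\dots,q_n$ at $x$ form a matrix with determinant $1$ and entries bounded by $e^{Cj}$. So for large $T$ the holomorphic forms
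$$\alpha_l=(\zeta q_l-u_l)\,dz_1\wedge\dots\wedge dz_n\qquad(0\le l\le n)$$
have independent $1$-jets at $x$. They are square integrable against $e^{-C_T\rho}$, so they extend to $X_\reg$. The mean value inequality in the boxes of \S1 shows that $\alpha_l/\Omega\in A$. The differentials of these $n+1$ functions span $T_x^*X$, and we select $n$ of them.

\section{The monodromy variety.}

Fix $f=(f_1,\dots,f_n)$ as in Proposition (4.3). By the Cauchy estimates in boxes, $J=df_1\wedge\dots\wedge df_n/\Omega$ belongs to $A$.

\St{Lemma (5.1)} {\it The field of fractions of $A$ is finite over $\C(f)$. Every holomorphic function on $X$ which is algebraic over $\C(f)$ belongs to $A$.}

\Proof Let $f_1,\dots,f_n\in A_{k_1}$. Suppose that $e$ elements of $A_{k_0}$ are linearly independent over $\C(f)$. Multiplying them by the monomials in $f$ of degree at most $k$, we obtain from Corollary (3.3)
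$$e\binom{k+n}{n}\le C(k_0+kk_1+1)^n .$$
As $k\to\infty$, this bounds $e$ independently of $k_0$.

Let $u$ be holomorphic and algebraic over $\C(f)$. Then $pu$ is integral over $\C[f]$ for some nonzero $p\in\C[f]$, so $pu\in A$. By the maximum principle, Lemma (1.3) and the compactness theorem, $r^{-1}\log|p_r|$ is bounded in $L^1$ on each box. Hence the integrals of $r^{-1}\log^+|u_r|$ on each box are bounded. The mean value inequality gives $u\in A$.

\medskip
Let $S=\{J\ne0\}\subset X$. By normality the vector fields $\partial/\partial f_j$ extend from $S_\reg$ to $S$. They are independent at every point, so $S$ is smooth \cite{Ro}. Thus $f:S\to\C^n$ is a connected Riemann domain.

\St{Lemma (5.2)} {\it $S$ is Stein.}

\Proof Let $\iota:S\to\hat S$ be the envelope of holomorphy, which is a Stein Riemann domain. Every meromorphic function on $S$ extends to $\hat S$ \cite{KaS}. So the inclusion $S\to\bar X$ extends to a meromorphic map on $\hat S$. In particular $\iota$ is injective. Let $\Gamma$ be the normalized graph, with projections $p:\Gamma\to\hat S$ and $q:\Gamma\to\bar X$. Put $E=q^*D$.

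The set $p(E)$ misses $\iota(S)$. It contains no hypersurface. For otherwise there would be a meromorphic function on the Stein manifold $\hat S$ with poles exactly on this hypersurface, and it would be holomorphic on $S$. So $E$ is $p$-exceptional.

Over a small ball in $\hat S$ write $q^*L=\OO(-E')$ with $E'$ exceptional. Since $L(mD)$ is ample for every $m\ge0$, a multiple of $mE-E'$ has no base points. Its sections are meromorphic functions on the ball without poles in codimension one, so they are holomorphic. Hence $mE\le E'$ for all $m$, and $E=0$.

Thus $q(\Gamma)\subset X$. Both $J$ and $1/J$ extend holomorphically to $\hat S$, so $J\circ q$ has no zero and $q(\Gamma)\subset S$. By the identity theorem $p=\iota\circ q$. Therefore $\iota$ is surjective.

\medskip
Choose $w\in A$ generating the field of fractions of $A$ over $\C(f)$, and let $e$ be its degree. Let $\Delta$ be the minimum of $1$ and the boundary distance of the Riemann domain $S$. By Lemma (5.2), $-\log\Delta$ is psh. Let $\HH$ be the space of holomorphic functions $u$ on $S$ with
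$$\int_S|u|^2\Delta^2(1+|w|^2)^{-e}(1+|f|^2)^{-n-2}<\infty .$$
Here and below we use the Euclidean measure in the coordinates $f$.

\St{Lemma (5.3)} {\it We have $J^{2n+2}\HH\subset A_k$ for some $k$. In particular $\dim\HH<\infty$.}

\Proof Take a coordinate ball $|z|<1$ in $X_\reg$ on which $|f|,|w|\le\Lambda$, where $\Lambda\ge1$. Let $|x|\le1/2$, and let $\mathcal J\ne0$ be the Jacobian determinant $\partial f/\partial z$ at $x$. At $x$ the inverse of the derivative of $f$ has norm at most $C\Lambda^{n-1}/|\mathcal J|$, and the second derivatives near $x$ are at most $C\Lambda$. So $f^{-1}$ has a branch, with values in our ball, on the ball with centre $f(x)$ and radius $\eta=c|\mathcal J|^2\Lambda^{-2n}\le1$. On half of this ball $\Delta\ge\eta/2$. The mean value inequality gives $|u(x)|\le C\Lambda^C\eta^{-n-1}\|u\|_\HH$, that is,
$$|\mathcal J^{2n+2}u(x)|\le C\Lambda^C\|u\|_\HH .$$
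So $J^{2n+2}u$ extends holomorphically to $X$. In the slice $\lambda=1/r$ of a box we can take $\Lambda=e^{Cr}$. This gives the lemma.

\medskip
We recall Ohsawa's extension theorem \cite{O} in the form that we need. Let $\psi$ be continuous and psh on $S$, and let $\Pi\subset\C^n$ be an affine subspace of codimension $l$. A holomorphic function on $f^{-1}(\Pi)$ which is square integrable against $e^{-\psi}$ has a holomorphic extension to $S$ which is square integrable against $e^{-\psi}(1+|f|^2)^{-l-1}$.

\St{Theorem (5.4)} {\it Let $X$ have a Boutroux degeneration, and let $A$ be its ring of holomorphic functions of exponential type. There is a nonzero $h\in A$ such that $A[1/h]$ is finitely generated, $Y=\Spec A[1/h]$ is smooth of dimension $n$, and the evaluation map
$$X\setminus\{h=0\}\longrightarrow Y$$
is biholomorphic.}

\Proof Take $\Pi$ to be a point. We see that every function with finite support on a fibre of $f|_S$ is the restriction of an element of $\HH$. So the fibres have at most $\dim\HH$ points, and $\HH$ separates the points of each fibre.

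Let $P(z,w)$ be the monic minimal polynomial of $w$, where $z$ now denotes the coordinates of the target of $f$. By Lemmas (5.1) and (5.3) we can choose a nonzero polynomial $h_0(z)$ with two properties. First,
$$Y=\{(z,w)\mid h_0(z)\ne0,\ P(z,w)=0\}$$
is defined and is finite and \'etale over $\{h_0\ne0\}$. Second, $J$, $1/J$ and all elements of $\HH$ are given by regular functions on $Y$. The variety $Y$ is smooth, affine and irreducible.

Put $h=h_0(f)$. Then $\{h\ne0\}\subset S$. The map $F=(f,w):\{h\ne0\}\to Y$ is locally biholomorphic. It is injective, because the elements of $\HH$ factor through it.

Suppose that $F$ is not surjective. Since $Y$ is connected, there is a straight segment in some sheet of $Y$ which lies in the image except for its end point $y_0=(z_0,w_0)$. Let $\Pi\subset\C^n$ be the complex line containing its projection. Let $\zeta$ be a unitary affine coordinate on $\Pi$ vanishing at $z_0$. Put
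$$Q(w)=\frac{P(z_0,w)}{w-w_0},\qquad u=\frac{Q(w)}{\zeta}.$$
For small $\zeta$ we have $Q(w)=O(\zeta)$ on every sheet except the one through $y_0$. Since $y_0$ is not in the image, $u$ is holomorphic on $S\cap f^{-1}(\Pi)$. For the same reason $\Delta\le|\zeta|$ on the remaining sheet. Hence
$$|u|\,\Delta\le C(1+|w|)^{e-1}\qquad\mbox{on }S\cap f^{-1}(\Pi).$$
This curve has a bounded number of sheets over $\Pi$. So $u$ is square integrable on it against $\Delta^2(1+|w|^2)^{-e}(1+|f|^2)^{-2}$. By Ohsawa's theorem $u$ extends to an element of $\HH$, which is regular on $Y$. But $Q(w_0)\ne0$, so $u$ is unbounded on the segment. This contradiction shows that $F$ is biholomorphic.

The elements of $A[1/h]$ are rational and holomorphic on $Y$, hence regular. Conversely $f$, $w$ and $1/h$ generate $\OO(Y)$. So $A[1/h]=\OO(Y)$, and the theorem is proved.

\St{Remark (5.5)} Suppose that $X$ does come from a linear problem, whose monodromy data are of exponential type and separate general points. Then these data generate the field $\C(Y)$. So $Y$ is birational to the usual monodromy variety.

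\section{B\"acklund transformations and first integrals.}

In \cite{SU} the B\"acklund transformations arise as flops. We show that every such map preserves $A$. In particular $A$ does not depend on the degeneration.

\St{Theorem (6.1)} {\it Let $X$ and $X'$ have Boutroux degenerations. A birational map between them which is an isomorphism in codimension one induces an isomorphism $A\simeq A'$.}

\Proof Let $X^0$ be a common smooth open subset with complements of codimension at least two. The three spaces have the same holomorphic functions.

Fix a nonzero $s_0\in V_0$. On $\bar X'$, the poles of $s/s_0$, for $s\in V_m$, are bounded by a fixed divisor plus $CmD'$. If $L'$ is sufficiently ample, there is therefore a nonzero $s'_0\in V'_0$ such that $s'=s\,s'_0/s_0$ lies in $V'_{Cm}$ for all such $s$. The function $\log\|s'\|-\log\|s\|$ is independent of $s$. It is locally integrable and locally bounded above on $X^0$.

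Let $k^{-1}\log\|s_k\|\to\phi\in\PP$. Then $k^{-1}\log\|s'_k\|$ has the same limit on $X^0$, and it is bounded above on $K'$ by Lemma (1.3). Proposition (3.5) for $X'$ gives $\phi\le C\rho'$, uniformly on $\PP$. So the forms $\alpha_l$ in the proof of Proposition (4.3) are square integrable against $e^{-C\rho'}$, and $f_1,\dots,f_n\in A'$. By Lemma (5.1), both $A$ and $A'$ consist of all holomorphic functions algebraic over $\C(f)$.

\medskip
We now introduce a time variable. Let $\mathfrak X$ be a normal quasi-projective variety with a $\C^*$-action satisfying (a). Let $\lambda$ and $t$ be regular functions of degrees $1$ and $\tau\ge0$. We let $t$ take values in $\mathcal T$, where $\mathcal T=\C$ if $\tau>0$, and $\mathcal T$ is Zariski open in $\C$ if $\tau=0$. Let $v$ be an algebraic vector field of degree $1-\tau$ with
$$v(\lambda)=0,\qquad v(t)=\lambda .$$
On $\{\lambda=1\}$ it defines a nonautonomous system with phase spaces $X(t)$. We make two assumptions.
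\begin{itemize}
\item[(e)] The fibre $\{\lambda=0\}$ is reduced. It has an equivariant morphism $\pi$ to an affine cone $B$, constant along $v$, such that $(t,\pi)$ is proper over $\mathcal T\times B$.
\item[(f)] For some $t_0\in\mathcal T$, with $t_0=0$ if $\tau>0$, the variety $\{t=t_0\}$ with $\lambda$ and $\pi$ is a Boutroux degeneration.
\end{itemize}

\St{Theorem (6.2)} {\it Every solution of this system continues along every path in $\mathcal T$. Every element of the ring $A$ of $X(t_0)$ extends to a holomorphic first integral over the universal covering of $\mathcal T$, which is of exponential type on each $X(t)$. These first integrals identify the solutions with $h\ne0$ with the points of $Y$. The nonlinear monodromy acts by automorphisms of $A$, hence birationally on $Y$.}

\Proof We use the slow variation of the energy, which goes back to \cite{Bo} (cf.\ \cite{DJ}). Define $\rho$ on $\mathfrak X$ as in \S1, using Simpson's theorem over $\mathcal T$ if $\tau=0$. Choose functions $H_1,\dots,H_p$ on $B$, of one degree $l$, whose only common zero is the vertex. Extend them to homogeneous regular functions $H_{j\alpha}$ on invariant affine open sets. Put $\tilde H_j=\sum\zeta_\alpha H_{j\alpha}$, where $\zeta_\alpha$ is a smooth partition of unity on the quotient. By (e), the functions $H_{j\alpha}-H_{j\beta}$ and $v(H_{j\alpha})$ are divisible by $\lambda$. So homogeneity gives
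$$|v\tilde H_j|+|\bar v\tilde H_j|\le C|\lambda|\rho^{\,l-\tau}$$
while $t$ stays in a compact subset of $\mathcal T$. For such $t$ and $\lambda=1$, the function $Q=1+\sum|\tilde H_j|^2$ is comparable to $\rho^{2l}$. Along a solution over a smooth path we get $|dQ|\le CQ\,|dt|$.

By Gronwall's lemma the solution stays in a compact set, and $\rho$ changes by a factor bounded independently of the solution. So continuation along the path is a biholomorphic map of phase spaces which preserves the functions of exponential type. The rest follows from Theorem (5.4).

\section{Two families of examples.}

\St{Example (7.1)} We insert $\lambda$ in Takano's coordinates for $P_{II}$ \cite[\S5]{SU}. Fix a parameter $\alpha\in\C$. Glue the planes with coordinates $(y,z)$, $(y',z')$, $(y'',z'')$, over the $(t,\lambda)$-plane, by $yy'=yy''=1$ and
$$z=y'(\lambda\alpha-y'z'),\qquad z+2y^2+t=y''\big(-\lambda(\alpha+1)-y''z''\big).$$
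As in \cite{SU}, the result $\mathfrak X$ is open in an iterated blow-up of a family of ruled surfaces, so it is quasi-projective. Give $y,z,t,\lambda$ the weights $1,2,2,3$. Then $z'$ and $z''$ have weight $4$, and (a) holds. The form $dy\wedge dz$ gives (d). The field
$$v=\lambda\frac{\partial}{\partial t}+\Big(y^2+z+\frac t2\Big)\frac{\partial}{\partial y}+(\lambda\alpha-2yz)\frac{\partial}{\partial z}$$
is regular in the three charts. The Hamiltonian $H=\frac12z(z+2y^2+t)-\lambda\alpha y$ is regular in the first two, and $H-\lambda y$ is regular in the third.

For $\lambda=0$, the level curves of $H$ are the quartics
$$\Big(z+y^2+\frac t2\Big)^2=\Big(y^2+\frac t2\Big)^2+2H,$$
completed by the two points $y'=0$ and $y''=0$. This gives (b) and (e) with $\pi=H$. On a smooth level curve, $\delta H$ is, up to sign, the class of the principal part $1/y''$ at the single point $y''=0$. It is nonzero, because no elliptic function has exactly one simple pole. So (c) holds, and Theorem (6.2) applies for every $\alpha$.

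\St{Example (7.2)} Let $\Gamma$ be a finite group of automorphisms of an abelian variety $F$. Etingof \cite{E} defines a sheaf of Cherednik algebras on $F/\Gamma$. It depends on couplings $\kappa$ attached to the reflection hypersurfaces and on a twist $\psi\in(H^{2,0}\oplus H^{1,1})(F)^\Gamma$. In the classical limit its spherical subalgebra is a commutative Poisson algebra. The relative spectrum is the Calogero--Moser space $X_{\kappa,\psi}$.

\St{Corollary (7.3)} {\it For every $F$, $\Gamma$ and $\kappa$, and all $\psi$ outside a hypersurface, the conclusion of Theorem (5.4) holds for $X_{\kappa,\psi}$.}

\Proof By the PBW theorem of \cite{E}, the spaces $X_{\lambda\kappa,\lambda\psi}$ form a flat family $\X$ with special fibre $M=T^*F/\Gamma$. It is the relative spectrum of a nonnegatively graded algebra over $F/\Gamma$. So it is quasi-projective and satisfies (a), and it is normal because $M$ is. The projection $M\to T_0^*F/\Gamma$ gives (b).

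The $g$-th power of the Poisson bivector has no zero on $M_\reg$. The closure of a divisor of zeros in $\X$ would be invariant. By (a) it would meet $M$ in codimension one, hence meet $M_\reg$. So there is no such divisor, and (d) holds.

At a fixed general point of the cone, the map in (c) is linear in $(\kappa,\psi)$. For $\kappa=0$ the family consists of twisted cotangent bundles modulo $\Gamma$, and the map is contraction with $\psi^{1,1}$. This is bijective for an invariant ample class. So for each $\kappa$ its determinant is a nonzero polynomial in $\psi$.

\medskip
For $\Gamma=1$ and $g=1$, this is Serre's surface biholomorphic to $(\C^*)^2$, and $A$ is the ring of Laurent polynomials. There one can take $h=1$. In general the following question remains.

\St{Question (7.4)} {\it If $\X$ is smooth and $X$ is symplectic, is $A$ finitely generated, and is the map $X\to\Spec A$ proper?}

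\end{document}
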